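\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\MM}{{\mathcal{M}}}
\newcommand{\st}{{\mathrm{Stab}}}
\newcommand{\ord}{{\mathrm{ord}}}
\newcommand{\Lie}{{\mathrm{Lie}}\,}
\newcommand{\im}{{\mathrm{Im}}\,}
\newcommand{\re}{{\mathrm{Re}}\,}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{klem}[equation]{Key Lemma}
\newtheorem{cl}[equation]{{\it Claim}}
\newtheorem{ex}[equation]{Example}
\newcommand{\QED}{\hfill{\it Q.E.D.}\par\medskip}
\newenvironment{pf}{{\it Proof.}\ }{\QED}

\title{The Second Main Theorem with Moving Targets for
Varieties of Maximal Albanese Dimension}
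\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
R. Nevanlinna asked whether his second main theorem persists when the
targets move slowly. With counting functions truncated at level one, this
was proved by K. Yamanoi in 2004 for all families of curves. In higher
dimension, Guo, Sun and Wang treated algebraic tori in 2022.

We solve the problem for all families of projective varieties of maximal
Albanese dimension, with an exceptional set independent of the holomorphic
curve. Both the variety and the divisor may move. We use a
codimension two estimate, as does the unicity theorem of Corvaja and
Noguchi, applying it
to a divisor and its derivative on a vector extension of the Albanese
variety. As a consequence we obtain a big Picard theorem for the
complement of a relatively ample divisor in an abelian scheme.
\end{abstract}

\section{Introduction and main results.}

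We study the value distribution of a holomorphic curve when the target
variety, and a divisor on it, move together with the variable.

Let $\pi:X\to Y$ be a surjective morphism with connected fibres between
smooth complex projective varieties, and let $D$ be a reduced divisor on
$X$. A holomorphic curve $f:\C\to X$ can be regarded as a point $f(z)$ of
the moving variety $\pi^{-1}(\pi(f(z)))$, on which $D$ cuts out a moving
divisor. The targets are said to {\it move slowly} if
$T_{\pi\circ f}(r)=o(T_f(r))||$; the notation is fixed in \S2.
For $D$ with normal crossings, the conjecture of Griffiths in Vojta's
truncated form \cite{v} predicts that
\begin{equation}
\label{conj}
T_f(r,K_X+D)\leq N_1(r,f^*D)+\epsilon T_f(r)||
\end{equation}
unless $f$ maps into a proper algebraic subset depending only on $X$, $D$
and $\epsilon$. The {\it moving target problem} is to prove \eqref{conj}
for transcendental $f$ when the targets move slowly. For families of
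marked projective lines it is Nevanlinna's problem on small functions.

We solve this problem when the general fibre of $\pi$ has {\it maximal
Albanese dimension}, i.e., when its Albanese map is generically finite
onto the image. The domain of $f$ may be any {\it end} $R$, that is, a
finite ramified covering of $\{|z|>r_0\}$. The counting function of its
ramification is denoted by $N_R(r)$; for entire curves $N_R=0$.

\begin{thm}
\label{main}
Assume that the general fibre of $\pi$ has maximal Albanese dimension.
Let $D$ be any reduced divisor on $X$, let $Z\subset X$ be a closed
subscheme of codimension at least two, and let $\epsilon>0$. Then there
are a proper algebraic subset $W\subset X$ and a constant $C>0$ such that
every holomorphic map $f:R\to X$ from an end with $f(R)\not\subset W$
satisfies
\begin{align}
\label{smt}
T_f(r,K_X+D)&\leq N_1(r,f^*D)+S_f(r)+O(\log r)||,\\
\label{gcd}
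m_f(r,Z)+N(r,f^*Z)&\leq S_f(r)+O(\log r)||,
\end{align}
where $S_f(r)=\epsilon T_f(r)+C\,(T_{\pi\circ f}(r)+N_R(r))$.
\end{thm}

{\bf N.B.} (i) Without truncation, moving targets were treated by Osgood
\cite{o} and Steinmetz \cite{st} on $\PP^1$, and by Ru and Stoll
\cite{rs} on $\PP^n$. With truncation at level one, Yamanoi \cite{y04a}
settled fibres of dimension one (of any genus, and with the sharp
coefficient of $N_R$), and Guo, Sun and Wang \cite{gsw} treated tori.
These are the two known cases recorded in the introduction of \cite{gnsw}.

(ii) Fixed targets correspond to the case where $Y$ is a point. That case
is the subject of Yamanoi \cite{y04b}, \cite{y15}; see \cite{nwy08} for
semi-abelian varieties.

(iii) Our constant $C$ is not effective. We do not obtain \eqref{conj}
when $T_{\pi\circ f}$ is comparable with $T_f$, and we do not treat
non-compact semi-abelian fibres.
\medskip

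As far as we know, the theorem is new already for a fixed abelian surface
with a moving divisor.

\begin{cor}
\label{const}
Let $M$ be a line bundle on a complex abelian variety $A\neq0$. Let
$g:\C\to|M|$ be a holomorphic family of divisors, at least one of which
is reduced, and let $Y$ be the Zariski closure of $g(\C)$. Let
$f:\C\to A$ be holomorphic, with $(f,g)(\C)$ Zariski dense in $A\times Y$
and $T_g(r)=o(T_f(r))||$. Then the set $\Sigma=\{z;\,f(z)\in g(z)\}$,
counted without multiplicities, satisfies
$$
N(r,\Sigma)=T_f(r,M)+o(T_f(r))||.
$$
\end{cor}

For fibres of logarithmic general type we get a bound for the order
function. Let $\Delta^*$ denote the punctured disc.

\begin{cor}
\label{big}
In Theorem \ref{main}, suppose that $K_X+D$ is big on the general fibre.
Then there are a proper algebraic subset $W\subset X$ and $C>0$ with the
following properties.
\begin{enumerate}
\item[{\rm(i)}] Every holomorphic $f:R\to X$ with $f(R)\not\subset W$
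satisfies
$$
T_f(r)\leq C\,(N_1(r,f^*D)+T_{\pi\circ f}(r)+N_R(r))+O(\log r)||.
$$
\item[{\rm(ii)}] A holomorphic map $f:\Delta^*\to X\setminus D$ with
image not in $W$ extends over the puncture as a map into $X$, provided
that $\pi\circ f$ extends.
\end{enumerate}
\end{cor}

Lang conjectured, and Siu and Yeung \cite{sy} proved, that an entire
curve in an abelian variety omitting an ample divisor is constant. The
following is a relative version. We say that a map from $\Delta^*$ to a
quasi-projective variety is {\it meromorphic at the puncture} if it
extends as a map into a projective compactification.

\begin{cor}
\label{lang}
Let ${\mathcal A}\to S$ be an abelian scheme over a quasi-projective
variety, and let $D$ be an effective relatively ample divisor on it. A
holomorphic map $\Delta^*\to{\mathcal A}\setminus D$ is meromorphic at
the puncture if its projection to $S$ is. In particular, over a smooth
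affine curve $S$, every transcendental holomorphic section meets $D$
infinitely often.
\end{cor}

{\bf N.B.} The value distribution of holomorphic sections was taken up by
Corvaja, Noguchi and Zannier \cite{cnz}, who proved results of
Bloch--Ochiai type for them. Brunebarbe \cite{br} studied entire curves
contained in the fibres of a family of maximal Albanese dimension. For
algebraic sections, on which Theorem \ref{main} says nothing, see Xie and
Yuan \cite{xy} and Gao \cite{g1}, \cite{g2}.
\medskip

Our argument resembles the Key Lemma of Corvaja and Noguchi \cite{cn}.
They join two curves into one and pass to its Zariski closure, which is a
translate of a group. Two divisors on this group either share a
component, or intersect in a set of codimension two, which the curve
rarely meets. We join a curve with its derivatives, take the Zariski
closure over a field of small functions, and apply the same alternative
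to a divisor and its derivative. For fixed targets, tangencies are
handled through codimension two in \cite{y04b}, \cite{nwy08}, and
ramification divisors through tangencies in \cite{nwy07}.

The theorems quoted in \cite{cn} are not available for a moving abelian
variety, so we have to prove substitutes. The group which appears is a
vector extension carrying a derivation, as in Buium's work \cite{b92}.
The main point is that it has no proper invariant subvariety (\S3). This
excludes a common component, and also bounds the proximity functions.
The codimension two estimate and Theorem \ref{main} are proved in \S4,
and the corollaries in \S5.

\section{Notation.}

We describe Nevanlinna theory on ends in (a), the field of small
functions in (b), and vector extensions in (c).
\medskip

(a) An {\it end} is a Riemann surface $R$ with a proper holomorphic
surjection $p:R\to\{|z|>r_0\}$ such that $\{|p|>r\}$ is connected for all
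$r\geq r_0$. We increase $r_0$ whenever convenient. Let $\MM(R)$ be the
field of meromorphic functions defined on some $\{|p|>r\}$, with the
derivation $\partial=d/dz$. Its finite extensions are the fields of the
ends covering $R$.

Fix $r_1>r_0$. To each radius $r>r_1$ we attach a measure space of
{\it places}. The {\it infinite places} are the points $w$ with
$|p(w)|=r$, with $\|\phi\|_w=|\phi(w)|$ and the measure
$d\arg p/(2\pi\deg p)$. The {\it finite places} are the points with
$r_1<|p(w)|<r$, with $\|\phi\|_w=e^{-\ord_w\phi}$ and the mass
$(\deg p)^{-1}\log(r/|p(w)|)$. Jensen's formula reads
\begin{equation}
\label{jensen}
\int\log\|\phi\|_w=O(\log r)\qquad(\phi\neq0).
\end{equation}
The {\it height}, or order function, of $x\in\PP^N(\MM(R))$ is
$T(r,x)=\int\log\max_k\|x_k\|_w$, and $T(r,\phi)=T(r,(1:\phi))$.
Proximity functions $m$ are integrals over the infinite places, and
counting functions $N$ are integrals over the finite ones. In $N_1$
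multiplicities are ignored. We write $T_f(r,M)$ for the order function
with respect to a line bundle $M$, and $T_f(r)$ when $M$ is a fixed ample
one. All these are defined up to $O(\log r)$, with constants which may
depend on the functions. The sign $||$ means that an estimate holds for
$r$ outside a set of finite measure.

We use the lemma on the logarithmic derivative,
\begin{equation}
\label{ldl}
m(r,\partial\phi/\phi)=O(\log^+T(r,\phi)+\log r)||
\end{equation}
(see \cite{nw}, and \cite{cdy} for the theory on ends). If $\phi$ has
degree $d$ over $\MM(R)$ and defines the end $R'$, its discriminant gives
\begin{equation}
\label{ram}
N_{R'}(r)\leq N_R(r)+(2d-2)T(r,\phi)+O(\log r).
\end{equation}
Here $N_R$ counts $w$ with multiplicity $e_w-1$, where $e_w$ is the
ramification index of $p$. At a finite place,
\begin{equation}
\label{ord}
\ord_w\partial\phi\geq\ord_w\phi-e_w,
\end{equation}
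and $\partial$ preserves holomorphy at $w$ if $e_w=1$.
\medskip

(b) To make $W$ and $C$ independent of $f$, we treat many curves at once,
using ultrafilters as in the theory of globally valued fields \cite{gvf}.
Let $J$ be a set with an ultrafilter, to which ``almost all $j$''
refers. Suppose that for each $j\in J$ we are given an end $R_j$, a
function $T_j(r)$ with $T_j(r)/\log r\to\infty$, and an ultrafilter on
the radii containing the complements of all sets of finite measure. For a
family $u=(u_j(r))$ of real functions put
$$
[u]=\lim_j\lim_r\frac{|u_j(r)|}{T_j(r)}\in[0,\infty],
$$
the limits being taken along the ultrafilters. Call $u$ {\it small} if
$[u]=0$, and {\it moderate} if $[u]<\infty$. Terms $O(\log r)$ are small,
even if their constants depend on $j$. {\it We assume that $(N_{R_j})$ is
small.}

Let $\Omega_1$ be the ultraproduct of the fields $\MM(R_j)$, and let
$\Omega$ be its algebraic closure. An element of $\Omega$ is represented
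by functions $\phi_j$ of bounded degree over $\MM(R_j)$. The constants of
$(\Omega,\partial)$ form the ultrapower $k$ of $\C$. Set
$$
F=\{\phi\in\Omega;\ (T(r,\phi_j))\hbox{ is small}\},\qquad
\Omega_0=F\,\Omega_1 .
$$
Then $F$ is an algebraically closed field containing $k$. By
\eqref{ram}, finitely many elements of $\Omega_0$ are defined on
coverings $R_j'$ of $R_j$ with $(N_{R_j'})$ small. We pass to such
coverings without changing the notation; this leaves $T,m,N$ unchanged and
does not increase $N_1$. By \eqref{ldl} and \eqref{ord}, $F$ and
$\Omega_0$ are stable under $\partial$, and
\begin{equation}
\label{ldl2}
m(r,\partial^n\phi/\phi)\hbox{ is small for every }
\phi\in\Omega_0^*\hbox{ of moderate height and }n\geq1.
\end{equation}

A family of functions of the places is {\it negligible} if the integral
of its absolute value is small. A family $\Sigma$ of discrete sets
$\Sigma_j\subset R_j$ is {\it thin} if $N(r,\Sigma)$ is small. For
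$\phi\in F^*$ the function $\log\|\phi\|_w$ is negligible, and it
vanishes at the finite places outside a thin set.

Let $Z$ be a closed subscheme of a projective variety over $F$, cut out
by forms $h_i$. For an $\Omega_0$-point $P=(x_k)$ outside $Z$ put
$$
\lambda_Z(P,w)=\min_i\log
\frac{\max_k\|x_k\|_w^{\deg h_i}}{\|h_i(x)\|_w}.
$$
These Weil functions are independent of the choices, non-negative,
additive, monotone and functorial, and for a divisor their integral is
the height of its line bundle. Each of these statements holds up to a
negligible function, respectively a small term, and the local statements
are exact at the finite places outside a thin set. Indeed, the usual
proofs \cite{s} use only \eqref{jensen} and finitely many polynomial
identities with coefficients in $F$.

The {\it locus} of an $\Omega$-point is the smallest closed subvariety
over $F$ containing it. The point is {\it generic} if its locus is the
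whole variety.

Finally, finitely many algebraic objects over $\Omega$ are defined over a
finitely generated subring. For almost all $j$ they can therefore be
{\it specialized} at the points $z$ of an end outside a discrete set,
keeping any finite list of constructible properties. Conversely, an
identity which holds on some disc for almost all $j$ holds in $\Omega$.
\medskip

(c) Let $A$ be an abelian variety over $F$, with universal vector
extension
$$
0\to V\to\tilde A\to A\to0 .
$$
We recall some standard facts (see \cite[\S3 and Appendix]{bp}). There
is a unique derivation $\delta$ of $\OO_{\tilde A}$ which extends
$\partial$ and is compatible with the group law; it is functorial in $A$.
We extend it to $\tilde A_\Omega$. Its logarithmic derivative
$\ell:\tilde A(\Omega)\to\Lie\tilde A\otimes\Omega$ is the homomorphism
defined by
\begin{equation}
\label{ell}
\partial(\phi(x))=(\delta\phi)(x)+(\ell(x)\phi)(x)
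\end{equation}
for local functions $\phi$, where $\ell(x)$ acts as an invariant vector
field. For $u\in V$ and a scalar $a$ we have
$\ell(au)=(\partial a)u+a\ell(u)$. After specialization,
$$
\tilde A_z=H_1(A_z,\C)/H_1(A_z,\Z),
$$
and $\ell(\exp\beta)$ is the derivative of $\beta$ in a flat basis of
homology. So over a disc the flow of $\delta$ is parallel transport,
which is an isomorphism of complex Lie groups between any two fibres.

Put $V_0=\Lie\tilde A$, $V_1=V$, and
$$
V_{i+1}=\{u\in V_i;\ \ell(u)\in V_i\}\qquad(i\geq1).
$$
Then $\ell$ induces a {\it linear} map $V_i\to V_{i-1}/V_i$ with kernel
$V_{i+1}$. Hence the $V_i$ are subspaces defined over $F$. They decrease
to the largest subspace $U\subset V$ with $\ell(U)\subset U$. We set
$$
E=E_A=\tilde A/U .
$$
This group inherits $\delta$ and $\ell$. The construction commutes with
products and takes isogenies to isogenies. We note two properties.
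\begin{enumerate}
\item[(E1)] A subspace of $(V/U)\otimes\Omega$ whose specializations are
preserved by parallel transport is zero. This is the maximality of $U$.
\item[(E2)] No proper algebraic subgroup of $E$ maps onto $A$. Indeed,
the quotient would be a vector group, whereas the torsion points are
Zariski dense in $\tilde A$.
\end{enumerate}

A closed subvariety is {\it invariant} under a derivation if its ideal
sheaf is. Subvarieties of $E_\Omega$ invariant under $\delta$ are called
{\it horizontal}; their specializations are preserved by parallel
transport. Recall that in characteristic zero the minimal primes of an
invariant ideal are invariant.

\section{Horizontal subvarieties.}

We first lift the points of $A$ to $E$ by means of their derivatives.
Embed $A$ in $\PP^N$ by a complete linear system $|M|$, with coordinates
$x_0,\ldots,x_N$. Let $A_l=\{x_l\neq0\}$, and let $E_l\subset E$ be its
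inverse image, which is affine.

\begin{lem}
\label{lift}
Every $P\in A(\Omega)$ has a lift $Q\in E(\Omega)$ with the following
property. Whenever $P\in A_l$, the values at $Q$ of the functions in
$F[E_l]$, and the coordinates of $\ell(Q)$, are polynomials over $F$ in
the $(x_k/x_l)(P)$ and their derivatives. If $P$ has a lift annihilated
by $\ell$, then $Q$ is that lift.
\end{lem}

\begin{pf}
For $i\geq0$ choose a subspace ${\mathfrak c}_i\subset V_i$ which maps
isomorphically onto a complement of the image of $\ell(V_{i+1})$ in
$V_i/V_{i+1}$. Put ${\mathfrak c}=U+\sum{\mathfrak c}_i$. For
$\xi\in V_i$ there is $u\in V_{i+1}$, depending linearly on $\xi$, with
$\xi-\ell(u)\in{\mathfrak c}_i+V_{i+1}$. By iteration, for each
$\xi\in V_0\otimes\Omega$ we find $u\in V\otimes\Omega$ with
$\xi-\ell(u)\in{\mathfrak c}\otimes\Omega$. It is obtained from $\xi$ by
a linear differential operator over $F$.

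This $u$ is unique modulo $U$. For if $u\in V_i$ and
$\ell(u)\in{\mathfrak c}$, the class of $\ell(u)$ in $V_{i-1}/V_i$ lies
both in the image of $\ell(V_i)$ and in the chosen complement, and so
$u\in V_{i+1}$.

Thus $P$ has exactly one lift $Q$ with
$\ell(Q)\in({\mathfrak c}/U)\otimes\Omega$. As $A_l$ is affine, there is
a regular section $\sigma:A_l\to\tilde A$. By \eqref{ell},
$\xi=\ell(\sigma(P))$ is a polynomial in the $(x_k/x_l)(P)$ and their
first derivatives. Since $Q$ is the class of $\sigma(P)-u$, the lemma
follows.
\end{pf}

The next statement is an analogue of Manin's theorem of the kernel
\cite{m}.

\begin{lem}
\label{kernel}
If $y\in E(\Omega)$ and $\ell(y)=0$, then $y\in E(F)$.
\end{lem}

\begin{pf}
By Lemma \ref{lift} it is enough to show that the image $P\in A(\Omega)$
of $y$ has small height.

Take $M$ symmetric and the embedding projectively normal. Then $A$ is the
fibre of an abelian scheme ${\mathcal A}\subset S\times\PP^N$ at a point
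$s\in S(F)$, where $S\subset\C^q$ is a smooth affine variety. We may
suppose that duplication on $\mathcal A$ is given by a vector $\Phi$ of
quartic forms over $\C[S]$ without common zero on $\mathcal A$. By the
Nullstellensatz, Tate's limit $G(s,x)=\lim4^{-n}\log|\Phi_s^n(x)|$ on the
cone over $\mathcal A$ satisfies
\begin{equation}
\label{tate}
\bigl|G(s,x)-\log|x|\bigr|\leq C_0\log(2+|s|),
\end{equation}
with $C_0$ depending only on these data (cf.\ \cite{cs}). Moreover $G$ is
a potential of the Betti form (cf.\ \cite{mok}). This means that, if
$\tau$ is a local period matrix in the Siegel half-space and $\zeta$ is
the abelian logarithm of $x$, then
\begin{equation}
\label{betti}
G-c_0\,{}^t(\im\zeta)(\im\tau)^{-1}\im\zeta
\quad\hbox{is pluriharmonic}
\end{equation}
for a constant $c_0>0$; one sees it by writing $x$ in theta functions.

Fix $j$ for which the data can be specialized, outside a discrete subset
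$\Sigma$ of an end $R$. On $R\setminus\Sigma$ let $H_\R\subset H_\C$ be
the local systems of first homology. The subbundle $U\subset V$ is flat,
and $V\cap\bar V=0$. The local system
$U_\R=(U\oplus\bar U)\cap H_\R$ is stable under the complex structure of
each fibre, so the Riemann form is non-degenerate on it. We get a
decomposition of real local systems
$$
H_\C=U\oplus H_\R\oplus iU_\R^\perp .
$$
Hence locally $y=\exp(b'+ib)$, with flat sections $b'$ of $H_\R$ and $b$
of $U_\R^\perp$. The only ambiguity is the addition of a lattice vector
to $b'$. In particular $b$ is single valued.

Let $h$ be the square of the length of $b$ for the hermitian form of the
polarization. We claim that $h$ is bounded near infinity. Suppose
$b\neq0$, and complete $b$ locally to a flat real symplectic basis, with
period matrix $\tau_1$. Then $h=((\im\tau_1)^{-1})_{11}$, and so
$$
1/h=\min\{{}^t\xi(\im\tau_1)\xi;\ \xi\hbox{ real},\ \xi_1=1\}.
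$$
This is a minimum of harmonic functions. Thus $1/h$ is positive and
superharmonic, and it extends as such across $\Sigma$. Choose $r_1$ so
that $\{|p|=r_1\}$ avoids $\Sigma$. Apply the minimum principle to
$1/h+\eta\log(|p|/r_1)$ and let $\eta\downarrow0$. It follows that on
$\{|p|\geq r_1\}$ the function $1/h$ is at least its minimum on
$\{|p|=r_1\}$. The claim is proved.

In the coordinate $\zeta$, the vectors $b'$ and $b$ are
$\alpha'+\tau\beta'$ and $u=\alpha+\tau\beta$, with real constant vectors
$\alpha,\beta,\alpha',\beta'$. Then $\im\zeta=(\im\tau)\beta'+\re u$ and
$h={}^t\bar u(\im\tau)^{-1}u$, whence
$$
{}^t(\im\zeta)(\im\tau)^{-1}\im\zeta-h
={}^t\beta'(\im\tau)\beta'+2\,{}^t\beta'\re u-{}^t\beta(\im\tau)\beta .
$$
The right side is harmonic. Represent $P_j$ by holomorphic functions
$x=(x_k)$ on $R$ without common zero. By \eqref{betti}, the function
$\psi=G(s_j,x)-c_0h$ is harmonic on $R\setminus\Sigma$. By \eqref{tate}
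and the claim,
$$
\bigl|\psi-\log|x|\bigr|\leq C_0\log(2+|s_j|)+O(1).
$$
At a point of $\Sigma$ with local coordinate $t$ we therefore have
$\psi=\kappa\log|t|+(\hbox{harmonic})$, where $|\kappa|$ is at most $C_0$
times the pole order of $s_j$. By Jensen's formula the mean of $\psi$
over $\{|p|=r\}$ is at most $C_0$ times the counting function of the
poles of $s_j$, up to $O(\log r)$. The mean of $\log|x|$ is $T(r,P_j)$.
Hence
$$
T(r,P_j)\leq C_0\,T(r,(1:s_j))+O(\log r).
$$
As $C_0$ does not depend on $j$ and $s\in S(F)$, this is small.
\end{pf}

{\bf N.B.} The lemma fails for general groups with a derivation. On the
additive group over $\C(z)$ with $\ell(u)=\partial u-u$, the point $e^z$
is horizontal, is not small, and omits $0$.
\medskip

We now pass from points to subvarieties. The geometry in the next proof
is that of the Mordell--Lang theorem over function fields \cite{b92},
\cite{h}. The use of jets is taken from Pillay and Ziegler \cite{pz}.

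\begin{prop}
\label{hor}
Every irreducible horizontal subvariety $H\subset E_\Omega$ is defined
over $F$.
\end{prop}

\begin{pf}
Abelian subvarieties of $A_\Omega$ are defined over $F$. We may replace
$A$ by an isogenous covering and $H$ by a component of its inverse image.
In this way any given abelian subvariety becomes a direct factor.

Let $B$ be the image of $\st(H)^0$ in $A$, and write $A=B\times B'$.
Parallel transport preserves $H$ and the group law, hence also
$\st(H)^0$. The projection of $\st(H)^0$ to $E_{B'}$ lies in the vector
part, so it is zero by (E1). By (E2), $\st(H)^0=E_B$. Thus
$H=E_B\times H'$, and we are reduced to the case where $\st(H)$ is
finite.

In that case, let $B$ denote instead the abelian subvariety generated by
the differences of points of the image of $H$, and again write
$A=B\times B'$. The differences of points of the projection of $H$ to
$E_{B'}$ generate a subspace of the vector part, which is zero by (E1).
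So $H=H_0\times\{y\}$ with $H_0\subset E_B$ horizontal and $\ell(y)=0$.
By Lemma \ref{kernel}, $y$ is defined over $F$. We may therefore assume
that $\st(H)$ is finite and that $B=A$.

We show that $A$ is then defined over $k$. For almost all $j$,
specialize over a disc on which $H_z$ is irreducible, has finite
stabilizer, and generates $A_z$. For a smooth point $x$ of $H_z$, let
$\gamma_n(x)$ be the image of the ideal of $H_z-x$ in
$\OO_{E_z,0}/{\mathfrak m}^{n+1}$. This defines an algebraic map from the
smooth locus of $H_z$ to a Grassmannian. The closed relations
$\gamma_n(x)=\gamma_n(x')$ decrease with $n$, and so become stationary.
Their intersection is the relation $H_z-x=H_z-x'$. Hence, for large $n$,
the image of $\gamma_n$ is birational to $H_z/\st(H_z)$.

Parallel transport from $z$ to $z'$ induces a linear isomorphism of the
algebras $\OO/{\mathfrak m}^{n+1}$. The resulting isomorphism of
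Grassmannians carries one image onto the other. So the varieties
$H_z/\st(H_z)$ are all birational to a single smooth projective variety,
and each $A_z$ is isogenous to a quotient of its Albanese variety. The
moduli map of the polarized family $A_z$ thus has countable image, and is
constant. Consequently the moduli point of $A$ is $k$-rational, and
$A\cong A_0\otimes_kF$.

The derivation $1\otimes\partial$ of $\tilde A_0\otimes_kF$ is $\delta$,
by uniqueness. Hence $U=V$ and $E=A$. An ideal invariant under
$1\otimes\partial$ is generated by elements with constant coefficients.
So $H$ is defined over $k\subset F$.
\end{pf}

\begin{cor}
\label{simple}
Let $Q\in E(\Omega)$ be such that $v=\ell(Q)$ is defined over $F$, and
put $\delta_v=\delta+v$. Then the locus of $Q$ is a translate of a
connected algebraic subgroup. If the image of $Q$ in $A$ is generic, then
$Q$ is generic, and $E$ has no non-empty proper $\delta_v$-invariant
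closed subvariety over $F$.
\end{cor}

\begin{pf}
By \eqref{ell},
\begin{equation}
\label{dv}
\partial(\phi(Q))=(\delta_v\phi)(Q),
\end{equation}
so the locus $\Lambda$ of $Q$ is $\delta_v$-invariant. Let $\Lambda'$ be
any irreducible $\delta_v$-invariant subvariety over $F$. Since
$\ell(x+Q)=\ell(x)+v$, formula \eqref{ell} shows that $H=\Lambda'-Q$ is
horizontal. By Proposition \ref{hor} it is defined over $F$. The closed
set $\{x;\ H+x=\Lambda'\}$ is then defined over $F$ and contains $Q$, so
it contains $\Lambda$. Hence
$$
\Lambda-\Lambda\subset\st(\Lambda').
$$
Taking $\Lambda'=\Lambda$, we see that $\Lambda$ is a translate of its
stabilizer. If $\Lambda$ dominates $A$, then $\Lambda=E$ by (E2), and the
inclusion gives $\Lambda'=E$.
\end{pf}

\section{Proof of Theorem \ref{main}.}

The theorem will be deduced from the following statement, in the setting
of \S2 (b).

\begin{klem}
\label{key}
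Let $A$ be an abelian variety over $F$, and let $P\in A(\Omega_0)$ have
moderate height. Then the locus of $P$ is a translate of an abelian
subvariety. If $P$ is generic, the following hold.
\begin{enumerate}
\item[{\rm(i)}] For every proper closed subscheme $Z\subset A$, the
function $\lambda_Z(P,w)$ is negligible on the infinite places and on
every thin set.
\item[{\rm(ii)}] If $Z$ has codimension at least two, then
$\lambda_Z(P,w)=0$ at the finite places outside a thin set.
\item[{\rm(iii)}] If $\Delta$ is a reduced divisor on $A$, then
$\lambda_\Delta(P,w)\leq1$ at the finite places outside a thin set.
\end{enumerate}
\end{klem}

\begin{pf}
Let $Q\in E(\Omega_0)$ be the lift of Lemma \ref{lift}. For each place
$w$ let $l(w)$ be the first index $l$ for which $\|x_l(P)\|_w$ is
maximal. When working on $E_l$ we consider only the places with $l(w)=l$.

At these places each non-zero $y=(x_k/x_l)(P)$ has $\|y\|_w\leq1$. At an
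infinite place, $|\partial^ny|\leq|\partial^ny/y|$. At a finite place,
$\partial^ny$ has a pole of order at most $2n(e_w-1)$. So
$\log^+\|\partial^ny\|_w$ is negligible, by \eqref{ldl2} and the
smallness of $N_{R_j}$. Lemma \ref{lift} now gives:
\begin{equation}
\label{bounded}
\log^+\|a(Q)\|_w\hbox{ is negligible on }\{l(w)=l\}
\hbox{ for every }a\in F[E_l].
\end{equation}
In particular the poles of $a(Q)$ among these places form a thin set.
The same bound holds, for every $l$, for the coordinates of $v=\ell(Q)$.
These do not depend on $l$, so they belong to $F$. Corollary
\ref{simple} applies and proves the first assertion. From now on $P$ is
generic, and hence so is $Q$.
\medskip

(i) Take a non-zero $\phi\in F[A_l]$ in the ideal of $Z$. The functions
$\delta_v^i\phi$ $(i\geq0)$ generate a non-zero invariant ideal of
$F[E_l]$. By Corollary \ref{simple} it is the unit ideal, say
$1=\sum_{i\leq n}a_i\delta_v^i\phi$. With \eqref{dv} we get
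$$
\frac1{\phi(P)}=\sum_{i\leq n}a_i(Q)\,
\frac{\partial^i(\phi(P))}{\phi(P)}.
$$
By \eqref{bounded} and \eqref{ldl2}, $\log^+\|1/\phi(P)\|_w$ is
negligible on the infinite places. At a finite place it is at most $ne_w$
plus a negligible function, by \eqref{ord}. The integral of $e_w$ over a
thin set $\Sigma$ is at most $N(r,\Sigma)+N_{R_j}(r)$, which is small.
Since $\lambda_Z(P,w)\leq\log^+\|1/\phi(P)\|_w$ up to a negligible
function, (i) follows.
\medskip

(ii) We prove more. Let $Z$ be a closed subset of $E$. We say that $Q$
{\it meets} $Z$ at a finite place $w$ if a fixed finite set of equations
of $Z\cap E_{l(w)}$, evaluated at $Q$, vanishes at $w$. By
\eqref{bounded} and the Nullstellensatz, this notion is independent of
the equations and compatible with finite unions, up to thin sets.

\begin{cl}
\label{codim}
If $Z\subset E$ has codimension at least two, then the set $\Sigma$ of
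finite places at which $Q$ meets $Z$ is thin.
\end{cl}

We may take $Z$ irreducible. Put $d=\dim A$ and $e=\dim E-d$. The
functions of degree at most one on the fibres of $E\to A$ form a vector
bundle
$$
0\to\OO_A\to{\mathcal F}\to\OO_A^e\to0 .
$$
Let $\bar E=\PP({\mathcal F})$, let $\Theta=\bar E\setminus E$ be the
tautological divisor, and let $\bar Z$ be the closure of $Z$. The
pull-back of $M$, again denoted by $M$, and $\Theta$ are nef, and
$M+\Theta$ is ample. The Chern classes of $\mathcal F$ vanish, so
$\Theta^{e+1}=0$. As $\mathrm{Sym}^t{\mathcal F}$ is an iterated
extension of trivial bundles,
\begin{equation}
\label{dimE}
h^0(\bar E,mM+t\Theta)=m^d\,h^0(A,M)\binom{t+e}{e}
\qquad(m\geq1,\ t\geq0).
\end{equation}
By Fujita's vanishing theorem \cite[Theorem 1.4.35]{l}, there is $m_0$
such that $h^0(\bar Z,mM+t\Theta)$ equals the Euler characteristic
$\chi(m,t)$ for all $m,t\geq m_0$. By Riemann--Roch on $\bar E$, this is
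a polynomial of total degree at most $d+e-2$ and of degree at most $e$ in
$t$. Its coefficient of $t^e$ is therefore $O(m^{d-2})$.

Let ${\mathcal J}_i\subset\OO_{\bar E}$ be the ideal sheaf of those
$\phi$ for which $\phi,\delta_v\phi,\ldots,\delta_v^{i-1}\phi$ vanish on
$Z$. The derivation $\delta_v$ is regular on $E$, so for some $c$ it maps
$\OO(t\Theta)$ into $\OO((t+c)\Theta)$ for every $t$. By Leibniz's rule,
$\phi\mapsto\delta_v^i\phi|_Z$ is $\OO$-linear on ${\mathcal J}_i$. It
induces an injection
$$
{\mathcal J}_i/{\mathcal J}_{i+1}\hookrightarrow\OO_{\bar Z}(ci\Theta).
$$
So the sections of $mM+t\Theta$ with local equations in ${\mathcal J}_n$
form a subspace of codimension at most $\sum_{i<n}\chi(m,t+ci)$.

Fix an integer $\rho\geq1$ and take $n=\rho m$. The last sum is a
polynomial in $t$ of degree at most $e$, whose coefficient of $t^e$ is
$O(\rho m^{d-1})$. Choose first $m$ and then $t$ large. By \eqref{dimE}
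the subspace contains a section $\sigma\neq0$.

Put $\phi_l=\sigma/x_l^m\in F[E_l]$. Since $Q$ is generic,
$\phi_l(Q)\neq0$. The function
$$
\mu(w)=-\log\|\phi_{l(w)}(Q)\|_w
=-\log\|\phi_0(Q)\|_w+m\log\max_k\|(x_k/x_0)(P)\|_w
$$
has integral $mT(r,P)+O(\log r)$, by \eqref{jensen}. Its negative part is
negligible, by \eqref{bounded}. For $i<n$ the function $\delta_v^i\phi_l$
vanishes on $Z$. Hence, at all $w\in\Sigma$ outside a thin set, $e_w=1$
and the derivatives $\partial^i(\phi_{l(w)}(Q))$, $i<n$, vanish. There
$\mu(w)\geq n=\rho m$. We conclude that
$$
[N(r,\Sigma)]\leq\rho^{-1}[T(r,P)].
$$
As $\rho$ is arbitrary, Claim \ref{codim} is proved. Applied to inverse
images of subsets of $A$, it gives (ii).
\medskip

(iii) Let $\phi_1,\ldots,\phi_q$ generate the ideal of $\Delta$ in
$F[A_l]$. They define a reduced divisor on $E_l$. Consider its
intersection with its derivative,
$$
Z_l=\{\phi_i=\delta_v\phi_i=0\hbox{ for all }i\}\subset E_l .
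$$
If $Z_l$ contained a component of the divisor, then $\delta_v$ would
preserve the maximal ideal at the generic point of that component. The
component would be invariant, contrary to Corollary \ref{simple}. So the
closure of $Z_l$ has codimension at least two. Outside a thin set,
$\lambda_\Delta(P,w)\geq2$ implies that all $\phi_i(P)$ and
$\partial(\phi_i(P))$ vanish at $w$, that is, $Q$ meets $Z_l$. By Claim
\ref{codim} this happens only on a thin set.
\end{pf}

{\it Proof of Theorem \ref{main}.}
Suppose that one of \eqref{smt}, \eqref{gcd} cannot be achieved by any
choice of $W$ and $C$. Let $J$ be the directed set of pairs $j=(W,C)$
with $W\supset D\cup Z$, and take an ultrafilter containing all sets
$\{j\geq j_0\}$. For each $j=(W,C)$ choose a counterexample
$f_j:R_j\to X$ with image not in $W$, and put $T_j=T_{f_j}$.

Both left sides are at most $cT_j(r)+O(\log r)$, with $c$ independent of
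$j$. So $T_j(r)\neq O(\log r)$, and $T_j(r)/\log r\to\infty$ by convexity
in $\log r$. The radii at which the inequality fails, with the term
$O(\log r)$ omitted, form a set of infinite measure. Choose the
ultrafilter on the radii to contain this set. Then
$$
\lim_r\frac{T_{\pi\circ f_j}(r)+N_{R_j}(r)}{T_j(r)}\leq\frac cC .
$$
Thus $T_{\pi\circ f_j}$ and $N_{R_j}$ are small, and \S2 (b) applies. We
reach a contradiction by showing that
\begin{equation}
\label{goal}
\begin{split}
&T_{f_j}(r,K_X+D)\leq N_1(r,f_j^*D)+(\hbox{small}),\\
&m_{f_j}(r,Z)+N(r,f_j^*Z)\hbox{ is small}.
\end{split}
\end{equation}

A given proper algebraic subset of $X$ contains $f_j(R_j)$ for almost no
$j$. Hence the point $P=(f_j)\in X(\Omega_1)$, which has moderate height,
defines an embedding $\C(X)\subset\Omega_1$. The subfield $K=\C(Y)$ lies
in $F$, and so does its algebraic closure $\bar K$. The geometric generic
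fibre $X_{\bar K}$ of $\pi$ is irreducible, and $P$ lies on none of its
proper subvarieties over $\bar K$. By hypothesis its Albanese map
$a:X_{\bar K}\to A$ is generically finite onto the image.

By Key Lemma \ref{key}, the locus of $a(P)$ is $y+B$, where $y\in A(F)$
and $B$ is an abelian subvariety, necessarily defined over $\bar K$. Let
$\bar a:X_{\bar K}\to A/B$ be the induced map. The point $\bar a(P)$ is
$F$-rational, and over $\bar K$ it is a generic point of the image of
$\bar a$. So the fibre of $\bar a$ through $P$ is obtained from the
generic fibre of $\bar a$ by extension of scalars to $F$.

Let $X_0$ be the component of this fibre containing $P$. It follows that
$X_0$ is smooth and projective over $F$, and that $K_X$ restricts to
$K_{X_0}$. Moreover $D_0=D|_{X_0}$ is reduced, and $Z_0=Z\cap X_0$ has
codimension at least two. Since $a$ is quasi-finite at $P$, the map
$$
a_0=a-y:X_0\to B
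$$
is generically finite. It is surjective, because $P_0=a_0(P)$ is generic
in $B$. We apply Key Lemma \ref{key} to $P_0$.

The scheme $Z_0$ lies in the inverse image of a subscheme of $B$ of
codimension at least two. By (i) and (ii), $\lambda_{Z_0}(P,w)$ is
negligible. This is the second line of \eqref{goal}.

Let $\Gamma$ be the ramification divisor of $a_0$; it is an effective
canonical divisor of $X_0$. Choose a reduced divisor $\Delta\subset B$
containing $a_0(\Gamma\cup D_0)$. By (iii), at the finite places outside
a thin set,
$$
\lambda_{a_0^*\Delta}(P,w)=\lambda_\Delta(P_0,w)\leq1 .
$$
As $D_0\leq a_0^*\Delta$, we get $\lambda_{D_0}(P,w)\leq1$ there. Let
$\Gamma_1$ be a component of $\Gamma$. If $a_0(\Gamma_1)$ is a divisor,
then $2\Gamma_1\leq a_0^*\Delta$, and the integer
$\lambda_{\Gamma_1}(P,w)$ vanishes outside a thin set. If not, the same
conclusion follows from (ii). Hence there is a thin set $\Sigma$ such
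that the integral of $\lambda_{\Gamma+D_0}(P,w)$ over the finite places
outside $\Sigma$ is at most $N_1(r,f_j^*D)$.

Finally, $\Gamma+D_0$ is bounded by a multiple of $a_0^*\Delta$. By (i),
the infinite places and $\Sigma$ contribute a small term. The total
integral is $T_{f_j}(r,K_X+D)$ up to a small term, and the first line of
\eqref{goal} follows. \QED

The set $W$ has to grow as $\epsilon$ decreases, even for fixed targets.

\begin{ex}
{\rm Let $Y$ be a point, let $X$ be the square of an elliptic curve
$\C/L$, and let $Z$ be the origin. For coprime integers $a,b$ put
$f(z)=([az],[bz])$. Then $f^{-1}Z=L$. For the product polarization,
$T_f(r)=(a^2+b^2+o(1))N(r,f^*Z)$. So \eqref{gcd} forces $W$ to contain
$f(\C)$ whenever $a^2+b^2<1/\epsilon$.}
\end{ex}

\section{Proofs of the corollaries.}

{\it Proof of Corollary \ref{const}.}
Replace $Y$ by a desingularization. The curve $g$ lifts to it, with order
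function $O(T_g(r)+\log r)$. Let $D$ be the universal divisor on
$X=A\times Y$. It contains no fibre of $X\to Y$, and its general fibre is
reduced, so $D$ is reduced. Both $D$ and $K_X+D$ differ from $M$ by
classes coming from $Y$. Since $f$ is a non-constant map into an abelian
variety, $\log r=o(T_f(r))$. Thus \eqref{smt}, applied to $(f,g)$ for
every $\epsilon$, gives $T_f(r,M)\leq N(r,\Sigma)+o(T_f(r))||$. The
reverse inequality is the first main theorem. \QED

{\it Proof of Corollary \ref{big}.}
For a sufficiently ample divisor $L$ on $Y$, the divisor $K_X+D+\pi^*L$
is big. By Kodaira's lemma there are an integer $n$ and a divisor $W'$
such that
$$
T_f(r)\leq nT_f(r,K_X+D)+nT_{\pi\circ f}(r,L)+O(\log r)
$$
if $f(R)\not\subset W'$. Now \eqref{smt} with $\epsilon=1/(2n)$ gives
(i). For (ii), identify $\Delta^*$ with $\{|z|>1\}$. Then (i) reads
$T_f(r)=O(\log r)||$. So $f$ has finite area near the puncture, and it
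extends. \QED

{\it Proof of Corollary \ref{lang}.}
Call the map $f$. Choose projective compactifications with a morphism
$\bar{\mathcal A}\to\bar S$, and let $X'$ be the Zariski closure of
$f(\Delta^*)$ in $\bar{\mathcal A}$. Stein factorization and resolution
give a birational morphism $X\to X'$ and a morphism $\pi:X\to Y$ as in
\S1, with $Y$ generically finite over the image of $X'$ in $\bar S$. The
map $f$ lifts to $X$ with Zariski dense image. We have
$T_{\pi\circ f}(r)=O(\log r)$, so $\pi\circ f$ extends.

The general fibre of $\pi$ maps birationally onto a subvariety of a fibre
of $\mathcal A$ which is not contained in $D$. It therefore has maximal
Albanese dimension and an effective canonical divisor. Let $D'$ be the
closure in $X$ of the reduced inverse image of $D$. Then $D'$, and hence
$K_X+D'$, is big on the general fibre, and the lift of $f$ omits $D'$. By
Corollary \ref{big} (ii), $f$ extends.

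A section over an affine curve which meets $D$ only finitely often omits
$D$ near each point at infinity. It is then meromorphic at all these
points, and so it is algebraic. \QED

\end{document}
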